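\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newtheorem*{THM}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bb}{\mathbb}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\dl}{\operatorname{lim}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\Fn}{\operatorname{Fn}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\sH}{\overline{H}}

\title[The threshold for simultaneous vanishing]{The exact threshold for simultaneously vanishing higher derived limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bergfalk and Lambie-Hanson showed that, after a Hechler iteration of weakly compact length, the Marde\v{s}i\'{c}--Prasolov system $\bA$ satisfies $\dl^n\bA=0$ for all $n>0$. With Hru\v{s}\'{a}k they later reached the same conclusion by adding $\beth_\omega$ Cohen reals. The least value of the continuum compatible with this conclusion was known only to lie between $\aleph_2$ and $\aleph_{\omega+1}$.

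We determine that value, and its analogue in each finite degree. Adding $\aleph_{n+1}$ Cohen reals to any model forces $\dl^k\bA=0$ for $1\leq k\leq n$, and in $\mathsf{ZFC}$ this vanishing implies $\mathfrak{d}\geq\aleph_{n+1}$. Adding strongly compact many Cohen reals gives vanishing in all positive degrees for all of the wider systems $\bA_\lambda$, with arbitrary coefficients. Hence strong homology is consistently additive on locally compact metric spaces; we prove in $\mathsf{ZFC}$ that it is not additive on Polish spaces. We also show that the Hechler iteration requires its large cardinal, and we refute a conjecture of Bergfalk and Lambie-Hanson about the standard model of Martin's Axiom.
\end{abstract}

\maketitle

\section{Introduction}

The derived limits of an inverse system measure the difference between solving a problem at each index and solving it at all indices together. When the index set is uncountable, this difference may depend on the ambient set theory. The best-known example is the system $\bA$, indexed by ${}^\omega\omega$, whose term at $f$ is the group of finitely supported integer-valued functions on the region below the graph of $f$. In this paper we determine exactly how large the continuum must be for the first $n$ derived limits of $\bA$ to vanish. We write $\bA_\lambda[K]$ for the analogous system indexed by ${}^\lambda\omega$ with coefficients in an abelian group $K$, omitting $\lambda$ when it is $\omega$ and $K$ when it is $\bb{Z}$.

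Interest in these systems comes from one of Milnor's axioms.

\begin{definition}[\cite{milnor}]
A homology theory $h_*$ is \emph{additive} on a class of spaces if the natural map $\bigoplus_i h_p(X_i)\to h_p(\coprod_i X_i)$ is an isomorphism whenever $p\geq 0$ and the spaces $X_i$ and their sum lie in that class.
\end{definition}

Marde\v{s}i\'{c} and Prasolov \cite{mp} proved that if strong homology is additive on closed subsets of Euclidean space then $\dl^n\bA=0$ for all $n>0$. They also proved that $\dl^1\bA\neq0$ under the continuum hypothesis. Dow, Simon and Vaughan \cite{dsv} weakened this hypothesis to $\mathfrak{d}=\aleph_1$, where $\mathfrak{d}$ is the dominating number, and derived $\dl^1\bA=0$ from the Proper Forcing Axiom. Kamo \cite{kamo} obtained $\dl^1\bA=0$ by adding $\aleph_2$ Cohen reals.

The first model of vanishing in all positive degrees is due to Bergfalk and Lambie-Hanson \cite{svhdl}; it is given by a finite-support iteration of Hechler forcing of weakly compact length. Bergfalk, Hru\v{s}\'{a}k and Lambie-Hanson \cite{bhlh} then showed that $\beth_\omega$ Cohen reals suffice. Bannister \cite{adlcm} extended their theorem to all coefficient groups and, with a number of Cohen reals depending on $\lambda$, to any one $\bA_\lambda$.

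In the other direction, $\mathfrak{d}=\aleph_n$ implies $\dl^n\bA\neq0$ in the presence of suitable guessing principles \cite{b, vv, clh, nwd}; see \cite{bm, cas} for further nonvanishing results. Casarosa and Lambie-Hanson removed the guessing at the price of a large coefficient group.

\begin{fact}[{\cite[Theorem A(1)]{clh}}]\label{clhfact}
If $n\geq1$ and $\mathfrak{d}=\aleph_n$, then $\dl^n\bA[\bb{Z}^{(\omega_n)}]\neq0$, where $\bb{Z}^{(\omega_n)}$ is the free abelian group of rank $\aleph_n$.
\end{fact}

For $\bA$ itself, the least value of the continuum compatible with vanishing in all positive degrees was known only to lie between $\aleph_2$ and $\aleph_{\omega+1}$. The problem of finding it was posed in \cite{svhdl} and again in \cite{bhlh, adlcm, clh, ayn, nwd}. Our main result is the following.

\begin{THM}
Let $n$ be a positive integer.
\begin{enumerate}
\item Adding $\chi\geq\aleph_{n+1}$ Cohen reals to any model of $\mathsf{ZFC}$ forces that $\dl^k\bA_\lambda[K]=0$ for all $1\leq k\leq n$, all infinite $\lambda\leq\chi$, and all abelian groups $K$.
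\item If $\dl^k\bA=0$ for all $1\leq k\leq n$, then $\mathfrak{d}\geq\aleph_{n+1}$.
\item If there is a strongly compact cardinal $\kappa\leq\chi$, then adding $\chi$ Cohen reals forces that $\dl^k\bA_\lambda[K]=0$ for all $k>0$, all infinite $\lambda$, and all abelian groups $K$.
\end{enumerate}
\end{THM}

Apply (1) over a model of $\mathsf{GCH}$ and compare with (2). The least value of the continuum compatible with vanishing in degrees $1,\dots,n$ is then seen to be exactly $\aleph_{n+1}$, and the least value compatible with vanishing in all positive degrees is exactly $\aleph_{\omega+1}$. In particular, the alternative ``$\dl^1\bA\neq0$ or $\dl^2\bA\neq0$'' considered by Moore \cite{moore} follows from $\mathfrak{d}\leq\aleph_2$. Parts (1) and (3) answer Bannister's questions \cite{ayn} of whether $\dl^2\bA_{2^{\aleph_0}}$ can vanish and whether the higher limits of all the $\bA_\lambda$ can vanish together. The proof of (2) answers another question from that paper.

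\begin{theorem}\label{coeffintro}
If $\dl^n\bA=0$ for all $n>0$, then $\dl^n\bA[K]=0$ for all $n>0$ and all abelian groups $K$.
\end{theorem}

The model of \cite{svhdl} differs from the Cohen models in satisfying $\mathfrak{b}=\mathfrak{d}$. We show that this accounts for its large cardinal. We also disprove the conjecture, made at the end of \cite{svhdl}, that the Hechler iteration can be replaced by the standard iteration for Martin's Axiom ($\mathsf{MA}$).

\begin{theorem}\label{scales}
\begin{enumerate}
\item If $\mathfrak{b}=\mathfrak{d}=\kappa$ and $\dl^1\bA=\dl^2\bA=0$, then $\kappa$ is weakly compact in $L$.
\item If $\kappa$ is strongly inaccessible, then every ccc poset of size $\kappa$ which forces $\mathsf{MA}+2^{\aleph_0}=\kappa$ also forces $\dl^2\bA\neq0$.
\end{enumerate}
\end{theorem}

Finally, \cite{svhdl} asks whether strong homology can be additive on Polish spaces, on locally compact metric spaces, or on metric spaces. Additivity was known to be consistent on locally compact metric spaces of bounded weight \cite{bbm, adlcm}, and the $\mathsf{ZFC}$ counterexamples of \cite{pra, icc} are nonmetrizable. We settle all three cases.

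\begin{theorem}\label{homology}
\begin{enumerate}
\item In the model of part (3) of the Main Theorem, strong homology is additive and has compact supports on the class of all locally compact metric spaces.
\item In $\mathsf{ZFC}$, strong homology is not additive on the class of Polish spaces.
\end{enumerate}
\end{theorem}

Section \ref{defs} introduces the complexes with which we compute. Section \ref{descentsec} contains our main tool, a descent lemma which takes the place of the multidimensional $\Delta$-systems of earlier work. Parts (1), (3) and (2) of the Main Theorem are proved in Sections \ref{cohensec}, \ref{widesec} and \ref{lowersec}, respectively. Section \ref{scalesec} proves Theorem \ref{scales} and Section \ref{polishsec} proves Theorem \ref{homology}. We end with some questions.

Our forcing notation is standard. $\Fn(\Theta,\omega)$ is the poset of finite partial functions from $\Theta$ to $\omega$, and a \emph{Cohen extension} is an extension by such a poset, possibly with $\Theta$ empty. We identify a generic filter with its union $x\in{}^\Theta\omega$. By the ccc, if $\mu$ is infinite then any subset of $V$ of size at most $\mu$ in $V[x]$ lies in $V[x\restriction\Theta']$ for some $\Theta'\in V$ of size at most $\mu$. The tuple $\vec{f}^{\,i}$ is $\vec{f}$ with its $i^{\mathrm{th}}$ entry deleted. A star on a relation allows finitely many exceptions, and $\mathfrak{c}=2^{\aleph_0}$.

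\section{Definitions and conventions}\label{defs}

\subsection{Set theoretic background}

Fix an infinite cardinal $\lambda$ and an abelian group $K$. Let $\Omega_\lambda={}^\lambda\omega$, ordered pointwise, and let $\Omega=\Omega_\omega$. For $f\in\Omega_\lambda$ let
\[I(f)=\{(\xi,m)\in\lambda\times\omega\mid m\leq f(\xi)\},\]
and for a tuple $\vec{f}$ let $I(\vec{f})=\bigcap_iI(f_i)$. The \emph{columns} of $\lambda\times\omega$ are the sets $\{\xi\}\times\omega$.

For $J\subseteq\lambda\times\omega$, let $K^{(J)}$ be the group of finitely supported functions $J\to K$, and let $K^{[J]}$ be the group of functions $J\to K$ whose support meets only finitely many columns. The two groups coincide if $J\subseteq I(f)$ for some $f$. We identify functions with their extensions by zero and write $b|J$ for the restriction of $b$ to $J$. The system $\bA_\lambda[K]$ consists of the groups $K^{(I(f))}$, for $f\in\Omega_\lambda$, and the restriction maps between them.

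\begin{definition}
For nonempty $Y\subseteq\Omega_\lambda$ and $J\subseteq\lambda\times\omega$, let $C(Y,J)$ be the cochain complex given by
\[C^q(Y,J)=\prod_{\vec{f}\in Y^{q+1}}K^{(J\cap I(\vec{f}))},\qquad (dc)(\vec{f})=\sum_{i\leq q+1}(-1)^ic(\vec{f}^{\,i})|I(\vec{f}).\]
Its cohomology groups are written $H^q(Y,J)$. We omit $J$ when $J=\lambda\times\omega$. For a cochain $c$, we obtain $c|J$ by restricting every value of $c$ to $J$, and $c\restriction Z$ by retaining only the tuples from $Z\subseteq Y$.
\end{definition}

\begin{lemma}\label{basic}
Let $q>0$.
\begin{enumerate}
\item If $J'\subseteq J$ then $C(Y,J)=C(Y,J')\oplus C(Y,J\setminus J')$.
\item $H^0(Y,J)$ is the group of functions $J\cap\bigcup_{f\in Y}I(f)\to K$ whose support has finite intersection with $I(f)$ for each $f\in Y$.
\item If $e\in C^q(Y,J)$ is a cocycle and $g\in Y$, then $e|I(g)$ is the coboundary of $\vec{f}\mapsto e(g,\vec{f})$. In particular, if $J\subseteq I(g)$ then $H^q(Y,J)=0$ and $H^0(Y,J)=K^{(J)}$.
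\item If $J$ is finite then $H^q(Y,J)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Items (1) and (2) are immediate, and (3) is the equation $(de)(g,\vec{f})=0$. By (1), it suffices to prove (4) when $J$ is a singleton. In that case either the complex is zero or (3) applies.
\end{proof}

The next definition extends to higher degrees the notion of an everywhere unbounded set, for which see \cite{bm}.

\begin{definition}
A set $Y\subseteq\Omega_\lambda$ is \emph{$0$-acyclic} if the sets $I(f)$ $(f\in Y)$ cover $\lambda\times\omega$ and every set which meets infinitely many columns has infinite intersection with one of them. It is \emph{$n$-acyclic} (for $K$) if in addition $H^q(Y)=0$ for $1\leq q\leq n$.
\end{definition}

Clearly $\Omega_\lambda$ is $0$-acyclic. By Lemma \ref{basic}, if $Y$ is $n$-acyclic then for every $J$,
\begin{equation}\label{acyc}
H^0(Y,J)=K^{[J]}\qquad\text{and}\qquad H^q(Y,J)=0\text{ for }1\leq q\leq n.
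\end{equation}

\subsection{Homological background}

It is standard (compare \cite[Section 2.2]{svhdl}) that
\[H^q(\Omega_\lambda)\cong\dl^q\bA_\lambda[K].\]
To recall the reason, associate to any inverse system $\mathbf{X}$ on $\Omega_\lambda$ the complex with terms $\prod_{\vec{f}}X_{\wedge\vec{f}}$, where $\wedge\vec{f}$ is the pointwise minimum. This is an exact functor of $\mathbf{X}$, and its $H^0$ is $\lim\mathbf{X}$. Moreover $\mathbf{X}$ embeds in the system $f\mapsto\prod_{h\leq f}X_h$, whose complex is a product of cochain complexes of simplices. So the cohomology groups form a universal $\delta$-functor.

We will apply the following standard exact sequence three times.

\begin{lemma}\label{double}
Let $n\geq1$, and let $(D^{p,q})_{p,q\geq0}$ be a double complex with differentials $\delta$ raising $p$ and $d$ raising $q$. Define complexes $R$ and $E$ by
\[R^q=\ker(\delta:D^{0,q}\to D^{1,q}),\qquad E^p=\ker(d:D^{p,0}\to D^{p,1}).\]
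Suppose that
\begin{enumerate}
\item[(a)] $H^p(D^{\bullet,q})=0$ for all $p>0$ and all $q$, and
\item[(b)] $H^q(D^{p,\bullet})=0$ for all $0<q<n$ and all $p$.
\end{enumerate}
Then there is an exact sequence, natural in $D$,
\[0\to H^n(E)\to H^n(R)\to H^n(D^{0,\bullet}),\]
in which the last map is induced by inclusion.
\end{lemma}

\begin{proof}
By (a), the inclusion of $R$ in the total complex is a quasi-isomorphism. So there is a spectral sequence with $\mathcal{E}_1^{p,q}=H^q(D^{p,\bullet})$ and $\mathcal{E}_2^{p,0}=H^p(E)$ which converges to $H^{p+q}(R)$. By (b), no nonzero differential enters $\mathcal{E}_r^{n,0}$ for $r\geq2$. The only other term of total degree $n$ is $\mathcal{E}_\infty^{0,n}\subseteq H^n(D^{0,\bullet})$.
\end{proof}

The first application is an abstract form of the propagation of triviality used in \cite{bhlh} and \cite{adlcm}.

\begin{lemma}\label{prop}
Let $n\geq1$ and $Z\subseteq Y\subseteq\Omega_\lambda$. If $Z$ is $(n-1)$-acyclic, then the restriction map $H^n(Y)\to H^n(Z)$ is injective. Consequently, for every $m\geq 0$, any superset of an $m$-acyclic set is $m$-acyclic.
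\end{lemma}

\begin{proof}
Let
\[D^{p,q}=\prod_{\vec{f}\in Y^{p+1}}\ \prod_{\vec{g}\in Z^{q+1}}K^{(I(\vec{f})\cap I(\vec{g}))}.\]
Each $D^{\bullet,q}$ is a product of complexes $C(Y,I(\vec{g}))$, so Lemma \ref{basic}(3) gives (a) and $R=C(Z)$. Each $D^{p,\bullet}$ is a product of complexes $C(Z,I(\vec{f}))$, so (\ref{acyc}) gives (b) and $E=C(Y)$. We obtain an injection $H^n(Y)\to H^n(Z)$.

Now define $D'$ in the same way with $Z$ in place of $Y$. The projection $D\to D'$ is the identity on $R$ and is the restriction map on $E$. By naturality our injection factors through the restriction map, which is therefore injective.
\end{proof}

With $\lambda$ fixed, call $K$ \emph{$n$-good} if $\dl^q\bA_\lambda[K]=0$ for $1\leq q\leq n$. Every group is $0$-good, and direct summands of $n$-good groups are $n$-good.

\begin{lemma}\label{good}
Let $n\geq1$ and let $0\to K'\to K\to K''\to0$ be exact.
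\begin{enumerate}
\item If $K'$ is $n$-good and $K$ is $(n-1)$-good, then $K''$ is $(n-1)$-good.
\item If $K$ is $n$-good and $K''$ is $(n-1)$-good, then $K'$ is $n$-good.
\end{enumerate}
In particular, if all divisible groups are $n$-good then all abelian groups are.
\end{lemma}

\begin{proof}
Use the long exact sequence of derived limits. Its first connecting map is zero, because $K^{[\lambda\times\omega]}\to(K'')^{[\lambda\times\omega]}$ is onto. For the last assertion, embed a given group in a divisible one and note that the quotient is divisible.
\end{proof}

A divisible group is a direct sum of copies of $\bb{Q}$ and of Pr\"{u}fer groups. Hence every divisible group in a forcing extension is isomorphic to one in the ground model. \emph{In parts (1) and (3) of the Main Theorem we may therefore assume that $K$ is divisible and belongs to the ground model.}

\section{A descent lemma for Cohen forcing}\label{descentsec}

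By Lemma \ref{basic}(3), a cocycle is trivial below each of its indices. We will show that, given vanishing in lower degrees, triviality below a single Cohen generic function implies triviality in the ground model. The method is to compare the trivializations belonging to several mutually generic functions. The complex which organizes this comparison is patterned on the Amitsur complex of descent theory \cite{amitsur}.

Fix a set $\Theta\supseteq\lambda$ and let $\bb{P}=\Fn(\Theta,\omega)$. For $x\in{}^\Theta\omega$ write $I(x)$ for $I(x\restriction\lambda)$. The power $\bb{P}^{p+1}$ adds a generic tuple $\vec{x}=(x_0,\dots,x_p)$, and each subtuple of $\vec{x}$ is generic for the corresponding power.

\begin{definition}
For $J\subseteq\lambda\times\omega$, let $N^p(J)$ be the group of $\bb{P}^{p+1}$-names for elements of $K^{(J\cap I(\vec{x}))}$, modulo forced equality. Write $c(\vec{x})$ for the interpretation of such a name $c$. Define $\delta:N^p(J)\to N^{p+1}(J)$ by
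\[(\delta c)(\vec{x})=\sum_{i\leq p+1}(-1)^ic(\vec{x}^{\,i})|I(\vec{x}).\]
\end{definition}

Being finitely supported, $c(\vec{x})$ is always an element of the ground model group $K^{(\lambda\times\omega)}$.

\begin{lemma}\label{names}
For every $J\subseteq\lambda\times\omega$, the sequence
\[0\to K^{[J]}\to N^0(J)\xrightarrow{\delta}N^1(J)\xrightarrow{\delta}\cdots\]
is exact, where $b\in K^{[J]}$ is sent to the name for $b|I(x_0)$.
\end{lemma}

\begin{proof}
The sequence is plainly a complex. It is exact at $K^{[J]}$ because each point of $J$ is forced into $I(x_0)$ by some condition.

Let $p\geq0$ and let $c\in N^p(J)$ satisfy $\delta c=0$. Fix a maximal antichain $\mathcal{A}\subseteq\bb{P}^{p+1}$ such that each $r=(r_0,\dots,r_p)\in\mathcal{A}$ decides $c$ to be some $c_r\in K^{(\lambda\times\omega)}$. Call a $(p+1)$-tuple $\vec{w}$ of functions from $\Theta$ to $\omega$ \emph{admissible} if it extends some $r\in\mathcal{A}$. The tuple may lie in any extension of $V$ and need not be generic. The condition $r$ is unique, and we put $c(\vec{w})=c_r$. For generic tuples this agrees with our earlier notation.

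If $\vec{w}$ is a $(p+2)$-tuple, every $\vec{w}^{\,i}$ is admissible, and $z\in J\cap I(\vec{w})$, then
\begin{equation}\label{identity}
\sum_{i\leq p+1}(-1)^ic(\vec{w}^{\,i})(z)=0.
\end{equation}
Indeed, a large enough finite part of $\vec{w}$ is a condition which forces both that $z\in I(\vec{x})$ and that $c(\vec{x}^{\,i})$ takes the value $c(\vec{w}^{\,i})$ for each $i$. This condition also forces $\delta c=0$.

For a function $y$ and a point $z=(\xi,m)$, let $y_z$ be the result of changing the value of $y$ at $\xi$ to $m$. Note that $z\in I(y_z)$ when $z\in\lambda\times\omega$.

\begin{claim}
There is a $y\in{}^\Theta\omega$ in $V$ such that, for every $\bb{P}^p$-generic $\vec{x}$, the tuples $(y,\vec{x})$ and $(y_z,\vec{x})$ $(z\in\lambda\times\omega)$ are all admissible.
\end{claim}

\begin{proof}
By the ccc there is a countably infinite $\Theta_0\subseteq\Theta$ containing all coordinates mentioned in $\mathcal{A}$. For $s\in\Fn(\Theta_0,\omega)^p$, let $U_s$ be the set of $w\in{}^{\Theta_0}\omega$ for which there is an $r\in\mathcal{A}$ such that $r_0\subseteq w$ and $(r_1,\dots,r_p)$ is compatible with $s$. This set is open, and it is dense since $\mathcal{A}$ is maximal. So $U=\bigcap_sU_s$ is comeager.

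Each of the countably many maps $w\mapsto w_z$ $(z\in\Theta_0\times\omega)$ is continuous and open. By the Baire category theorem, some $w\in U$ therefore has $w_z\in U$ for all such $z$. Any extension $y$ of $w$ to $\Theta$ is as required, by density.
\end{proof}

For a $\bb{P}^p$-generic $\vec{x}$ and $z\in J\cap I(\vec{x})$, define
\[b(\vec{x})(z)=c(y_z,\vec{x})(z).\]
When $p=0$ the tuple $\vec{x}$ is empty, and this defines in $V$ a function on all of $J$.

Let $r\in\mathcal{A}$ be the condition extended by $(y,\vec{x})$. If $z=(\xi,m)$ and $\xi\notin\dom(r_0)$, then $(y_z,\vec{x})$ also extends $r$, and so $b(\vec{x})(z)=c_r(z)$. Since $\dom(r_0)$ and the support of $c_r$ are finite, the support of $b(\vec{x})$ meets only finitely many columns. Thus $b\in K^{[J]}$ if $p=0$. If $p>0$ then $I(\vec{x})$ meets each column in a finite set, so $b\in N^{p-1}(J)$.

Finally, let $\vec{x}$ be $\bb{P}^{p+1}$-generic and let $z\in J\cap I(\vec{x})$. Equation (\ref{identity}) applies to $(y_z,\vec{x})$ and gives
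\[c(\vec{x})(z)=\sum_{i\leq p}(-1)^ic(y_z,\vec{x}^{\,i})(z)=\sum_{i\leq p}(-1)^ib(\vec{x}^{\,i})(z).\]
Hence $c$ is the image of $b$.
\end{proof}

In the next lemma the set $Y$ and the group $K$ are those of the ground model, while the complex $C(Y)$ is recomputed in each extension.

\begin{lemma}[Descent]\label{descent}
Let $n\geq1$, and suppose that $Y\subseteq\Omega_\lambda$ is $(n-1)$-acyclic in every Cohen extension. Let $e\in C^n(Y)$ be a cocycle. If some condition in $\bb{P}$ forces that $e|I(x_0)$ is a coboundary, then $e$ is a coboundary in the ground model.
\end{lemma}

\begin{proof}
We first check that every condition forces $e|I(x_0)$ to be a coboundary. A generic $x$ can be changed in finitely many places to a generic $x'$ extending the given condition. Then $V[x']=V[x]$ and $I(x)\setminus I(x')$ is finite, so Lemma \ref{basic}(1) and (4) apply.

Now form, in the ground model, the double complex
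\[D^{p,q}=\prod_{\vec{f}\in Y^{q+1}}N^p(I(\vec{f})).\]
Lemma \ref{names}, applied to each $J=I(\vec{f})$, gives hypothesis (a) of Lemma \ref{double} and shows that $R=C(Y)$.

By the maximum principle, $D^{p,q}$ is the group of $\bb{P}^{p+1}$-names for elements of $C^q(Y,I(\vec{x}))$, and a name which is forced to be a coboundary is the coboundary of a name. Since $\bb{P}^{p+1}$ forces that $Y$ is $(n-1)$-acyclic, (\ref{acyc}) gives hypothesis (b). It also identifies $E^p$ with the group of names for elements of $K^{[I(\vec{x})]}=K^{(I(\vec{x}))}$. Thus $E=N^\bullet(\lambda\times\omega)$, and $H^n(E)=0$ by a second application of Lemma \ref{names}.

By Lemma \ref{double}, the map $H^n(Y)\to H^n(D^{0,\bullet})$ is injective. It sends the class of $e$ to the class of the name for $e|I(x_0)$, which is zero.
\end{proof}

\section{Cohen forcing and $\dl^n\bA$}\label{cohensec}

Each application of the descent lemma gains one degree at the cost of one cardinal.

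\begin{theorem}\label{cohen}
Let $n\geq0$, let $\lambda$ and $K$ belong to $V$, and let $\langle g_\alpha\mid\alpha<\omega_{n+1}\rangle$ be the sequence of elements of $\Omega_\lambda$ added by $\Fn(\omega_{n+1}\times\lambda,\omega)$. Then $Y=\{g_\alpha\mid\alpha<\omega_{n+1}\}$ is $n$-acyclic in every Cohen extension of $V[\langle g_\alpha\mid\alpha<\omega_{n+1}\rangle]$.
\end{theorem}

\begin{proof}
Such an extension has the form $V[x]$, where $x\in{}^\Theta\omega$ is Cohen generic, $\Theta\supseteq\omega_{n+1}\times\lambda$, and $g_\alpha(\xi)=x(\alpha,\xi)$. Let
\[W_\alpha=V\big[x\restriction(\Theta\setminus(\{\alpha\}\times\lambda))\big].\]
Then $g_\alpha$ is $\Fn(\lambda,\omega)$-generic over $W_\alpha$, and $V[x]=W_\alpha[g_\alpha]$. Any subset of $V$ of size at most $\aleph_n$ in $V[x]$ belongs to $W_\alpha$ for all sufficiently large $\alpha<\omega_{n+1}$.

We argue by induction on $n$. Suppose that $n=0$. The sets $I(g_\alpha)$ cover $\lambda\times\omega$ by genericity. If $S$ meets infinitely many columns, then so does some countable $S'\subseteq S$. Choose $\alpha$ with $S'\in W_\alpha$. Then $S'\cap I(g_\alpha)$ is infinite by genericity.

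Now let $n>0$ and put $Z=\{g_\beta\mid\beta<\omega_n\}$. By the inductive hypothesis $Z$ is $(n-1)$-acyclic in $V[x]$, and by Lemma \ref{prop} so is $Y$. Let $e\in C^n(Y)$ be a cocycle in $V[x]$. Its restriction $e\restriction Z$ is coded by a function from $(\omega_n)^{n+1}$ to $K^{(\lambda\times\omega)}$. We may therefore choose $\alpha\geq\omega_n$ with $e\restriction Z\in W_\alpha$.

Every Cohen extension of $W_\alpha$ is a Cohen extension of $V[\langle g_\beta\mid\beta<\omega_n\rangle]$, so $Z$ is $(n-1)$-acyclic in each of them. Since $g_\alpha\in Y$, Lemma \ref{basic}(3) shows that $(e\restriction Z)|I(g_\alpha)$ is a coboundary in $W_\alpha[g_\alpha]$. By Lemma \ref{descent}, applied in $W_\alpha$, the cocycle $e\restriction Z$ is a coboundary. By Lemma \ref{prop}, applied in $V[x]$, so is $e$.
\end{proof}

\begin{proof}[Proof of part (1) of the Main Theorem]
Fix $\lambda\leq\chi$. As noted at the end of Section \ref{defs}, we may assume that $K\in V$. The poset for adding $\chi$ Cohen reals is isomorphic to $\Fn(\chi\times\lambda,\omega)$. By Theorem \ref{cohen}, in the extension $\Omega_\lambda$ has an $n$-acyclic subset. By Lemma \ref{prop}, $\Omega_\lambda$ is itself $n$-acyclic.
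\end{proof}

\section{Strong compactness and $\dl^n\bA_\lambda$}\label{widesec}

When $\lambda>\chi$, the extension contains no $\Fn(\lambda,\omega)$-generic function. We obtain a substitute from an elementary embedding. Recall that if $\kappa$ is strongly compact, then for every $\lambda$ there are an elementary $j:V\to M$, with $M$ transitive and critical point $\kappa$, and a set $B\in M$ such that $j[\lambda]\subseteq B\subseteq j(\lambda)$ and $M\vDash|B|<j(\kappa)$ \cite[Theorem 22.17]{kanamori}.

\begin{proof}[Proof of part (3) of the Main Theorem]
Let $W$ be an extension of $V$ by $\Fn(\chi,\omega)$. Fix $\lambda$ and a divisible $K\in V$, and let $Y=(\Omega_\lambda)^W$. We show by induction on $n$ that $Y$ is $n$-acyclic in every Cohen extension of $W$. Since $W$ is one such extension, this suffices.

Let $n=0$. A set meeting infinitely many columns has a countable subset which does the same, and this subset lies in an extension of $W$ by a countable poset $\bb{C}$. Work in $W$, and let $\dot{S}$ be a $\bb{C}$-name forced to meet infinitely many columns. List $\bb{C}$ as $\langle r_i\mid i<\omega\rangle$, with each condition appearing infinitely often. Choose $r_i'\leq r_i$ and points $(\xi_i,m_i)$, with the $\xi_i$ distinct, such that $r_i'\Vdash(\xi_i,m_i)\in\dot{S}$. Take $f\in Y$ with $f(\xi_i)=m_i$ for all $i$. By density, a generic filter contains $r_i'$ for infinitely many $i$. So $\dot{S}\cap I(f)$ is forced to be infinite.

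Now let $n>0$. Write the given Cohen extension of $W$ as $V[x]$, where $x\in{}^\theta\omega$ for an ordinal $\theta\geq\chi$ and $W=V[x\restriction\chi]$. Let $e\in C^n(Y)$ be a cocycle in $V[x]$. Take $j$, $M$ and $B$ as above, and an injection $\pi:B\to j(\kappa)\setminus\kappa$ in $M$. The range of $\pi$ is contained in $\Theta=j(\theta)\setminus j[\theta]$. Since $K$ is divisible, there is a homomorphism $\rho:j(K)\to K$ in $V$ with $\rho(j(a))=a$ for all $a\in K$.

Let $y$ be $\Fn(\Theta,\omega)$-generic over $V[x]$, and put $x'=(x\circ j^{-1})\cup y$. Then $x'$ is $\Fn(j(\theta),\omega)$-generic over $V$, hence over $M$, and it extends $j(r)$ for every finite $r\subseteq x$. So in $V[x][y]$ the embedding lifts to $j:V[x]\to M[x']$, and $j(Y)$ is the set of all functions from $j(\lambda)$ to $\omega$ in $M[x'\restriction j(\chi)]$. In particular $j(Y)$ contains the function $h$ which equals $x'\circ\pi$ on $B$ and is zero elsewhere. Define $g:\lambda\to\omega$ by
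\[g(\xi)=h(j(\xi))=y(\pi(j(\xi))).\]
If we identify $\lambda$ with a subset of $\Theta$ by the injection $\xi\mapsto\pi(j(\xi))$, which lies in $V$, then $g=y\restriction\lambda$.

For $\vec{f}\in Y^n$ and $z\in I(g)\cap I(\vec{f})$ we have $j(z)\in I(h)\cap I(j(\vec{f}))$, so we may define
\[\psi(\vec{f})(z)=\rho\Big(j(e)\big(h,j(\vec{f})\big)\big(j(z)\big)\Big).\]
Each $\psi(\vec{f})$ is finitely supported, and $\psi\in V[x][y]$. For $\vec{f}\in Y^{n+1}$ and $z\in I(g)\cap I(\vec{f})$, the cocycle identity for $j(e)$ at $(h,j(\vec{f}))$ gives
\[(d\psi)(\vec{f})(z)=\rho\Big(j(e)\big(j(\vec{f})\big)\big(j(z)\big)\Big)=\rho\big(j(e(\vec{f})(z))\big)=e(\vec{f})(z).\]
Thus $e|I(g)$ is a coboundary in $V[x][y]$. By the inductive hypothesis, $Y$ is $(n-1)$-acyclic in every Cohen extension of $V[x]$. Lemma \ref{descent} now shows that $e$ is a coboundary in $V[x]$.
\end{proof}

\section{The dominating number and $\dl^n\bA$}\label{lowersec}

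From now on $\lambda=\omega$. To use Fact \ref{clhfact} we must pass from integer coefficients to uncountable ones. This is possible because a column has room for countably many copies of itself.

\begin{lemma}\label{power}
If $n\geq1$ and $K$ is $(n-1)$-good, then $\dl^n\bA[K^\omega]$ embeds in $\dl^n\bA[K]$. Consequently, if $K$ is $n$-good then so is the product $K^\omega$.
\end{lemma}

\begin{proof}
Fix a bijection $(m,k)\mapsto\langle m,k\rangle$ from $\omega^2$ to $\omega$. For a tuple $\vec{f}$ from $\Omega$ let
\[P(\vec{f})=\{(i,\langle m,k\rangle)\mid(i,m)\in I(\vec{f}),\ k<\omega\},\]
and consider the double complex
\[D^{p,q}=\prod_{\vec{f}\in\Omega^{p+1}}\ \prod_{\vec{g}\in\Omega^{q+1}}K^{(P(\vec{f})\cap I(\vec{g}))}.\]
For each $\vec{g}$ there is an $f\in\Omega$ with $I(\vec{g})\subseteq P(f)$. The argument of Lemma \ref{basic}(3), with the sets $P(f)$ in place of the sets $I(f)$, therefore gives hypothesis (a) of Lemma \ref{double} and shows that $R=C(\Omega)$.

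Each $D^{p,\bullet}$ is a product of complexes $C(\Omega,P(\vec{f}))$, and $\Omega$ is $(n-1)$-acyclic for $K$. So (\ref{acyc}) gives hypothesis (b) and shows that $E^p=\prod_{\vec{f}}K^{[P(\vec{f})]}$. Send $b\in K^{[P(\vec{f})]}$ to the function
\[(i,m)\mapsto\big(b(i,\langle m,k\rangle)\big)_{k<\omega}.\]
This defines an isomorphism $K^{[P(\vec{f})]}\cong(K^\omega)^{(I(\vec{f}))}$ which commutes with restrictions. Hence $H^n(E)=\dl^n\bA[K^\omega]$, and Lemma \ref{double} provides the embedding.
\end{proof}

\begin{theorem}\label{coeff}
Let $n\geq1$ and suppose that $\bb{Z}$ is $n$-good. Then every abelian group is $(n-1)$-good, and every free abelian group is $n$-good.
\end{theorem}

\begin{proof}
By Lemma \ref{power}, $\bb{Z}^\omega$ is $n$-good. Applying $\operatorname{Hom}(-,\bb{Z})$ to a countable free resolution of $\bb{Q}$ gives an exact sequence
\[0\to\bb{Z}^\omega\to\bb{Z}^\omega\to\operatorname{Ext}(\bb{Q},\bb{Z})\to0.\]
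By Lemma \ref{good}(1), $\operatorname{Ext}(\bb{Q},\bb{Z})$ is $(n-1)$-good. It is a nonzero rational vector space, so its summand $\bb{Q}$ is $(n-1)$-good. By Lemma \ref{good}(1) again, so is $\bb{Q}/\bb{Z}$. By Lemma \ref{power}, so is
\[(\bb{Q}\oplus\bb{Q}/\bb{Z})^\omega.\]
This group is divisible, and its torsion-free rank and all of its $p$-ranks equal $\mathfrak{c}$. Every divisible group of size at most $\mathfrak{c}$ is thus isomorphic to one of its summands, and so is $(n-1)$-good.

A cochain in $C(\Omega)$ involves at most $\mathfrak{c}$ elements of its coefficient group. If that group is divisible, these elements lie in a divisible subgroup of size at most $\mathfrak{c}$. Hence all divisible groups are $(n-1)$-good, and by Lemma \ref{good} all abelian groups are.

Lemma \ref{good}(2) now shows that every subgroup of $\bb{Z}^\omega$ is $n$-good. Since $\bb{Z}^\omega$ is torsion-free of size $\mathfrak{c}$, it has free subgroups of every rank up to $\mathfrak{c}$. Free groups of larger rank are $n$-good as well, again because a cochain involves at most $\mathfrak{c}$ elements.
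\end{proof}

Theorem \ref{coeffintro} follows at once.

\begin{proof}[Proof of part (2) of the Main Theorem]
Suppose that $\bb{Z}$ is $n$-good and that $\mathfrak{d}=\aleph_m$ for some $1\leq m\leq n$. By Theorem \ref{coeff} we have $\dl^m\bA[\bb{Z}^{(\omega_m)}]=0$. This contradicts Fact \ref{clhfact}.
\end{proof}

Since $\mathfrak{d}$ has uncountable cofinality, vanishing in all positive degrees implies $\mathfrak{d}\geq\aleph_{\omega+1}$. We can also now describe the small Cohen models completely.

\begin{corollary}
Let $n\geq1$, and add $\aleph_n$ Cohen reals to a model of $\mathfrak{c}\leq\aleph_n$. In the extension, for $k>0$, we have $\dl^k\bA\neq0$ if and only if $k=n$.
\end{corollary}

\begin{proof}
The extension satisfies $\mathfrak{d}=\aleph_n$. This implies $\dl^k\bA=0$ for $k>n$, by Goblot's theorem \cite{goblot} (see \cite{b}). Part (1) of the Main Theorem gives vanishing for $0<k<n$, and part (2) then gives $\dl^n\bA\neq0$.
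\end{proof}

\section{Scales, Martin's Axiom and $\dl^2\bA$}\label{scalesec}

\subsection{Scales}

A sequence $\langle c_\alpha:\alpha\to\bb{Z}\mid\alpha<\kappa\rangle$ is \emph{coherent} if $c_\alpha=^*c_\gamma\restriction\alpha$ for all $\alpha<\gamma<\kappa$. It is \emph{trivial} if some $c:\kappa\to\bb{Z}$ satisfies $c_\alpha=^*c\restriction\alpha$ for all $\alpha$.

\begin{fact}\label{square}
Let $\kappa$ be regular and uncountable. If $\kappa$ is not weakly compact in $L$, then $\square(\kappa)$ holds \cite{todpairs}. If $\square(\kappa)$ holds, then there is a nontrivial coherent sequence of length $\kappa$ \cite{konig} (see also \cite{coo}).
\end{fact}

\begin{proof}[Proof of Theorem \ref{scales}(1)]
The cardinal $\kappa$ is regular, and $\kappa>\aleph_1$ by the Main Theorem. By Fact \ref{square}, it suffices to show that a given coherent sequence $\langle c_\alpha\mid\alpha<\kappa\rangle$ is trivial. Let $K$ be the free abelian group with basis $\{t_\beta\mid\beta<\kappa\}$. By Theorem \ref{coeff}, $\dl^2\bA[K]=0$.

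Fix a $<^*$-increasing and $<^*$-cofinal sequence $\langle f_\beta\mid\beta<\kappa\rangle$ in $\Omega$, and let $a_\beta\subseteq\omega\times\omega$ be the graph of $f_\beta$. For $f\in\Omega$ let $\alpha(f)$ be the least $\alpha$ with $f<^*f_\alpha$. Then $\alpha(f_\beta)=\beta+1$, and $a_\beta\cap I(f)$ is finite whenever $\beta\geq\alpha(f)$. Define $\varphi(f,g):I(f,g)\to K$ by
\[\varphi(f,g)=\sum_{\beta<\min\{\alpha(f),\alpha(g)\}}\big(c_{\alpha(g)}(\beta)-c_{\alpha(f)}(\beta)\big)\,t_\beta\,1_{a_\beta}.\]
By coherence this is a finite sum. In $(d\varphi)(f,g,h)$, the terms with $\beta$ below all of $\alpha(f),\alpha(g),\alpha(h)$ cancel, and the others are finitely supported on $I(f,g,h)$. So $d\varphi$ is a cocycle in $C^2(\Omega)$, and hence $d\varphi=d\psi$ for some $\psi\in C^1(\Omega)$. Applying Lemma \ref{basic}(4) to $\varphi-\psi$ at each point separately, we find functions $\tau(f):I(f)\to K$, of arbitrary support, with $\varphi-\psi=d\tau$. Thus
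\[\tau(g)-\tau(f)=^*\varphi(f,g)\quad\text{on }I(f,g).\]

Let $\tau^\beta(f)$ be the $t_\beta$-coordinate of $\tau(f)$. For $\beta<\gamma$ we obtain
\begin{equation}\label{ongraph}
\tau^\beta(f_\gamma)-\tau^\beta(f_\beta)=^*c_{\gamma+1}(\beta)-c_{\beta+1}(\beta)\quad\text{on }a_\beta.
\end{equation}
Put $v(\beta)=c_{\beta+1}(\beta)-m$ if $\tau^\beta(f_\beta)$ takes a single value $m$ at all but finitely many points of $a_\beta$, and put $v(\beta)=0$ otherwise.

Fix $\gamma$. The range of $\tau(f_\gamma)$ is countable, so $\tau^\beta(f_\gamma)=0$ for all but countably many $\beta<\gamma$. For each such $\beta$, (\ref{ongraph}) gives $v(\beta)=c_{\gamma+1}(\beta)$. Hence every $c_\gamma$ differs from $v\restriction\gamma$ on a countable set. By Fodor's lemma, applied to the ordinals of cofinality $\omega_1$, there is an $\eta<\kappa$ such that $c_\gamma$ agrees with $v$ on $[\eta,\gamma)$ for unboundedly many $\gamma$. Then $c_\eta\cup(v\restriction[\eta,\kappa))$ trivializes the sequence.
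\end{proof}

A finite-support Hechler iteration of regular uncountable length $\kappa$ forces $\mathfrak{b}=\mathfrak{d}=\kappa$. Together with \cite{svhdl}, this shows that over $L$ such an iteration forces all higher limits of $\bA$ to vanish if and only if $\kappa$ is weakly compact.

\subsection{Martin's Axiom}

In this subsection $K=\bb{Z}$. The reason that $\mathsf{MA}$ leads to a nontrivial $2$-cocycle is that it trivializes all small ones, so that a recursive construction can pass through every limit stage.

\begin{lemma}\label{malemma}
Assume $\mathsf{MA}$. If $Z\subseteq\Omega$ is nonempty and $|Z|<\mathfrak{c}$, then $H^2(Z)=0$.
\end{lemma}

\begin{proof}
Let $e\in C^2(Z)$ be a cocycle. Consider the poset of pairs $(F,\psi)$ such that $F\subseteq Z$ is finite and nonempty, $\psi\in C^1(F)$, and $d\psi=e\restriction F$, ordered by extension.

We claim that $(F,\psi)$ and $(F',\psi')$ are compatible whenever $\psi$ and $\psi'$ agree on pairs from $F\cap F'$. We define a common extension $\psi''$ one point $z\in\omega\times\omega$ at a time. For all but finitely many $z$, every value of $\psi$, $\psi'$ and $e\restriction(F\cup F')$ vanishes at $z$, and there we let $\psi''$ vanish too.

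For any other $z$, let $F_z=\{f\in F\mid z\in I(f)\}$, define $F_z'$ similarly, and use the subscript $z$ for evaluation of cochains at $z$. By Lemma \ref{basic}(4), $e_z=d\sigma$ for some $1$-cochain $\sigma$ on $F_z\cup F'_z$. For the same reason, $\psi_z-\sigma=du$ on $F_z$ and $\psi'_z-\sigma=du'$ on $F'_z$ for some integer-valued functions $u$ and $u'$. The difference $u-u'$ is constant on $F_z\cap F'_z$. After adding a constant to $u'$ we may therefore put $\psi''_z=\sigma+d(u\cup u')$. This proves the claim.

Each $C^1(F)$ is countable, so the poset is ccc by the claim and the $\Delta$-system lemma. Each singleton $\{f\}$ carries the condition given by $\psi(f,f)=e(f,f,f)$, so by the claim the conditions with $f\in F$ are dense. A filter meeting these $|Z|$ dense sets yields a $\psi\in C^1(Z)$ with $d\psi=e$.
\end{proof}

The recursion below adapts Bergfalk's construction from $\diamondsuit(S^2_1)$ \cite[Theorem 4.1]{b}. We use the following form of Hausdorff's gap theorem.

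\begin{fact}[{\cite[Theorem 3.3.13]{walks}}]\label{gap}
For every strictly $\subseteq^*$-increasing sequence $\langle A_\xi\mid\xi<\omega_1\rangle$ of subsets of a countable set, there are sets $B_\xi$ such that $B_\xi=^*B_\eta\cap A_\xi$ for all $\xi<\eta$, while no set $B$ satisfies $B_\xi=^*B\cap A_\xi$ for all $\xi$.
\end{fact}

\begin{proof}[Proof of Theorem \ref{scales}(2)]
We may assume that the poset has underlying set $\kappa$. Work in a generic extension $V[G]$. Since $\mathfrak{b}=\mathfrak{c}=\kappa$, we can write $\Omega$ as the union of a continuous increasing chain $\langle Z_\alpha\mid\alpha<\kappa\rangle$ of nonempty sets of size less than $\kappa$, with functions $h_\alpha\in Z_{\alpha+1}$ such that $f<^*h_\alpha$ for all $f\in Z_\alpha$.

\begin{claim}\label{guess}
There are sets $\mathcal{B}_\alpha\subseteq C^1(Z_\alpha)$, each of size less than $\kappa$, such that every $\psi\in C^1(\Omega)$ satisfies $\psi\restriction Z_\alpha\in\mathcal{B}_\alpha$ for club many $\alpha$.
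\end{claim}

\begin{proof}
Let $\mathcal{S}_\alpha$ consist of the sets $\{\beta\mid\exists r\in G\ (\beta,r)\in T\}$, where $T\in V$ is a subset of $\alpha\times\alpha$. Then $|\mathcal{S}_\alpha|<\kappa$, because $\kappa$ is inaccessible in $V$. Each $X\subseteq\kappa$ has a nice name made of countable antichains, so $X\cap\alpha\in\mathcal{S}_\alpha$ for club many $\alpha$. Now a $1$-cochain is a subset of $\Omega^2\times\bb{Z}^{(\omega\times\omega)}$. A fixed bijection from this set to $\kappa$ carries $Z_\alpha^2\times\bb{Z}^{(\omega\times\omega)}$ onto $\alpha$ for club many $\alpha$, and we use it to pull back the sets $\mathcal{S}_\alpha$.
\end{proof}

\begin{claim}\label{many}
If $\cf(\alpha)=\omega_1$ then $|H^1(Z_\alpha,I(h_\alpha))|\geq\kappa$.
\end{claim}

\begin{proof}
Among the $h_\beta$ $(\beta<\alpha)$ there is a $<^*$-increasing sequence $\langle g_\xi\mid\xi<\omega_1\rangle$ which is $<^*$-cofinal in $Z_\alpha$. For an infinite $x\subseteq\omega$ let $J_x=I(h_\alpha)\cap(x\times\omega)$, and apply Fact \ref{gap} to the sets $A_\xi=J_x\cap I(g_\xi)$. For $f\in Z_\alpha$, choose $\xi$ with $f<^*g_\xi$ and let $\varphi(f)$ be the restriction of $1_{B_\xi}$ to $J_x\cap I(f)$. Then $\theta_x=d\varphi$ is a cocycle in $C^1(Z_\alpha,J_x)$.

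If $\theta_x=d\sigma$ with $\sigma\in C^0(Z_\alpha,J_x)$, then the functions $\varphi(f)-\sigma(f)$ have a common extension $w$, and $B=w^{-1}\{1\}$ contradicts the choice of the $B_\xi$. So $\theta_x$ is not a coboundary. On the other hand, if $x\cap x'$ is finite then $\theta_{x'}|J_x$ is a coboundary, by Lemma \ref{basic}(4). An almost disjoint family of size $\mathfrak{c}$ thus gives $\mathfrak{c}$ distinct classes.
\end{proof}

We build cocycles $e_\alpha\in C^2(Z_\alpha)$, each extending the earlier ones. Let $e_0=0$, and take unions at limit stages. Given $e_\alpha$, use Lemma \ref{malemma} to choose $\psi_\alpha\in C^1(Z_\alpha)$ with $d\psi_\alpha=e_\alpha$. If $\cf(\alpha)=\omega_1$, then by Claim \ref{many} we can add a cocycle to $\psi_\alpha$ so as to arrange that
\begin{equation}\label{diag}
(\psi-\psi_\alpha)|I(h_\alpha)\text{ is not a coboundary, for any }\psi\in\mathcal{B}_\alpha\text{ with }d\psi=e_\alpha.
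\end{equation}
Extend $\psi_\alpha$ by zero to $\bar\psi_\alpha\in C^1(Z_{\alpha+1})$, and let $e_{\alpha+1}=d\bar\psi_\alpha$.

Let $e=\bigcup_\alpha e_\alpha$, and suppose that $e=d\psi$. By Claim \ref{guess} there is an $\alpha$ of cofinality $\omega_1$ with $\psi\restriction Z_\alpha\in\mathcal{B}_\alpha$. The cochain $(\psi\restriction Z_{\alpha+1})-\bar\psi_\alpha$ is a cocycle. Since $h_\alpha\in Z_{\alpha+1}$, its restriction to $I(h_\alpha)$ is a coboundary, by Lemma \ref{basic}(3). Restricting further to $Z_\alpha$ contradicts (\ref{diag}). Hence $H^2(\Omega)\neq0$.
\end{proof}

\section{Strong homology of metric spaces}\label{polishsec}

Bannister \cite[Theorem 1.1]{ayn} proved that strong homology is additive and has compact supports on locally compact metric spaces of weight at most $\lambda$ if and only if $\dl^n\bA_\lambda=0$ for all $n>0$. So Theorem \ref{homology}(1) follows from part (3) of the Main Theorem.

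For Theorem \ref{homology}(2) we need the following properties of the integral strong homology groups $\sH_p$ $(p\in\bb{Z})$; see \cite[Chapters 17--19]{ssh}.
\begin{enumerate}
\item[(S1)] The Eilenberg--Steenrod axioms hold for closed pairs of metrizable spaces.
\item[(S2)] If $X$ is a zero-dimensional compact metric space, then $\sH_0(X)$ is naturally the inverse limit of the groups $H_0$ of its finite discrete quotients. Equivalently, it is the group of finitely additive integer-valued measures on the clopen subsets of $X$.
\item[(S3)] A map which induces isomorphisms of all homology pro-groups induces isomorphisms of all strong homology groups.
\end{enumerate}
Property (S3) comes from the natural exact sequences which build strong homology from the derived limits of the homology pro-groups.

The hypothesis of (S3) holds for any map which induces isomorphisms in \v{C}ech cohomology with all coefficient groups. Indeed, for divisible $K$ the functor $(G_i)_i\mapsto\operatorname{colim}_i\operatorname{Hom}(G_i,K)$ is exact on pro-groups, and it takes the $q^{\mathrm{th}}$ homology pro-group of a space $P$ to $\check{H}^q(P;K)$. A pro-group annihilated by all of these functors is zero, as one sees by embedding each $G_i$ in a divisible group.

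\subsection{Two constructions}

Let $B$ and $Q$ be Polish spaces, let $C\subseteq B$ be closed and nonempty, and let $u:Q\to B\setminus C$ be continuous. Give the disjoint union $Q\cup C$ the topology generated by the open subsets of $Q$ and the preimages of open subsets of $B$ under $u\cup\mathrm{id}_C$. The resulting space $Q\cup_uC$ is Polish. To see this, fix an embedding $\iota:Q\to[0,1]^\omega$. The map given by
\[q\mapsto\big(u(q),\operatorname{dist}(u(q),C)\,\iota(q)\big),\qquad c\mapsto(c,0)\]
embeds $Q\cup_uC$ in $B\times\bb{R}^\omega$ as a union of two Polish subspaces, and hence as a $G_\delta$ set. We use two instances of this construction.

First, given a map $f:P\to X$ of Polish spaces and a nonempty finite $F\subseteq X$, let
\[P[F]=f^{-1}(X\setminus F)\cup_fF.\]
This space maps to $X$, and the preimages of neighborhoods of a point $x\in F$ form a neighborhood base at $x$. For $F\subseteq F'$ there are natural maps $P\to P[F]\to P[F']$ over $X$.

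Second, the \emph{cylinder} of a map $v:Q\to Q'$ of Polish spaces is
\[(Q\times[0,1))\cup_{v\times\mathrm{id}}(Q'\times\{1\}),\]
formed with $B=Q'\times[0,1]$. It deformation retracts to $Q'$. The \emph{telescope} $T$ of a sequence $Q_0\to Q_1\to\cdots$ is obtained by joining the successive cylinders end to end. It is Polish, being a countable locally finite union of closed Polish subspaces. It has a height function $t:T\to[0,\infty)$ with $t^{-1}\{k\}=Q_k$. The next lemma is Milnor's \cite{milnor}, applied to this metrizable telescope.

\begin{lemma}\label{tel}
For any coefficient group there are natural exact sequences
\[0\to\dl^1_k\check{H}^{q-1}(Q_k)\to\check{H}^q(T)\to\dl_k\check{H}^q(Q_k)\to0.\]
If $\sH_0$ is additive on Polish spaces, then each element of $\sH_0(T)$ comes from $\sH_0(Q_k)$ for some $k$.
\end{lemma}

\begin{proof}
The set $T_k=t^{-1}[k-\frac23,k+\frac23]$ deformation retracts to $Q_k$, and $T_k\cap T_{k+1}$ is the product of $Q_k$ with an interval. Apply the Mayer--Vietoris sequence to the union of the even $T_k$ and the union of the odd $T_k$. Since \v{C}ech cohomology takes sums to products, this gives the first assertion.

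For the second, note that by (S1) the group $\sH_{-1}(Q)$ is a natural direct summand of $\sH_0(Q\times S^1)$. So $\sH_{-1}$ is also additive on Polish spaces. Up to signs, the Mayer--Vietoris sequence therefore reads
\[\bigoplus_k\sH_0(Q_k)\to\sH_0(T)\to\bigoplus_k\sH_{-1}(Q_k)\xrightarrow{1-s}\bigoplus_k\sH_{-1}(Q_k),\]
where $s$ is induced by the maps $Q_k\to Q_{k+1}$. As $1-s$ is injective, the first map is onto. Finally, the images of the groups $\sH_0(Q_k)$ increase with $k$.
\end{proof}

\subsection{The failure of additivity}

\begin{proof}[Proof of Theorem \ref{homology}(2)]
Suppose that $\sH_0$ is additive on Polish spaces. Fix a countable compact metric space $X$ all of whose finite Cantor--Bendixson derivatives are nonempty. Write $X$ as the union of nonempty finite sets $F_1\subseteq F_2\subseteq\cdots$.

By a \emph{space over $X$} we mean a Polish space $P$ with a continuous surjection $f:P\to X$. Let $\Gamma P$ be the telescope of
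\[P\to P[F_1]\to P[F_2]\to\cdots.\]
This is again a space over $X$, and the inclusion $i:P\to\Gamma P$ commutes with the maps to $X$.

By (S2), each $a\in\sH_0(P)$ determines a measure $f_*a$ on $X$. The \emph{support} of a measure is the set of points all of whose neighborhoods contain a clopen set of nonzero measure. Say that $P$ has \emph{rank at most $r$} if, for every $a\in\sH_0(P)$, the $r^{\mathrm{th}}$ derivative of the support of $f_*a$ is empty.

\begin{claim}\label{rank}
If $P$ has rank at most $r$, then $\Gamma P$ has rank at most $r+1$.
\end{claim}

\begin{proof}
By Lemma \ref{tel}, it suffices to consider a measure $\mu$ coming from some $\sH_0(P[F_k])$. Let $U\subseteq X\setminus F_k$ be clopen in $X$. The preimage of $U$ in $P[F_k]$ is clopen and coincides with its preimage in $P$. So the restriction of $\mu$ to $U$ comes from $\sH_0(P)$, and the $r^{\mathrm{th}}$ derivative of the support of $\mu$ misses $U$. That derivative is therefore contained in the finite set $F_k$, and the next one is empty.
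\end{proof}

\begin{claim}\label{kill}
For every $q$ and every coefficient group, the image of $i^*:\check{H}^q(\Gamma P)\to\check{H}^q(P)$ is contained in $f^*\check{H}^q(X)$.
\end{claim}

\begin{proof}
Let $w\in\check{H}^q(\Gamma P)$ and $x\in X$, and choose $k$ with $x\in F_k$. Up to homotopy, $i$ factors through the natural map $P\to P[F_k]$. On some neighborhood of the point $x$ of $P[F_k]$, the class $w$ is zero if $q>0$ and constant if $q=0$. So $x$ has a clopen neighborhood $U$ in $X$ such that $i^*w$ is zero, respectively constant, on $f^{-1}(U)$. By compactness, $X$ has a finite partition into such sets $U$. The claim follows.
\end{proof}

Let $P_0$ be the set $X$ with the discrete topology. By additivity it has rank at most $1$. Let $P_{r+1}=\Gamma P_r$, let $T$ be the telescope of $P_0\to P_1\to\cdots$, and let $f:T\to X$ be the induced map. By Lemma \ref{tel} and Claim \ref{rank}, the support of each measure in $f_*\sH_0(T)$ has an empty finite derivative. In particular, no such measure has support $X$.

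On the other hand, each map $\check{H}^q(X)\to\check{H}^q(P_r)$ is injective, because $P_r\to X$ is onto and $\check{H}^q(X)=0$ for $q>0$. By Claim \ref{kill}, the quotient of the tower $(\check{H}^q(P_r))_r$ by the constant tower $\check{H}^q(X)$ has zero bonding maps. So $(\check{H}^q(P_r))_r$ has limit $\check{H}^q(X)$ and vanishing $\dl^1$. By Lemma \ref{tel}, $f$ induces isomorphisms in \v{C}ech cohomology with all coefficients. By (S3), $f_*:\sH_0(T)\to\sH_0(X)$ is onto.

It remains to exhibit a measure with support $X$. Take a refining sequence of finite clopen partitions of $X$ with mesh tending to zero. Recursively assign a nonzero integer to each piece, in such a way that the value of a piece is the sum of the values of its immediate successors. The resulting measure has support $X$, which is a contradiction.
\end{proof}

\section{Conclusion}

The questions posed in \cite{svhdl} are now answered, but three natural strengthenings of our results remain unproved. The first concerns the large cardinal in part (3) of the Main Theorem. By part (1), none is needed for widths up to the continuum.

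\begin{question}
Does the statement ``$\dl^n\bA_\lambda=0$ for all $n>0$ and all $\lambda$'' have large cardinal strength?
\end{question}

If $\mathfrak{d}=\aleph_n$, then part (2) produces a nonzero limit in one of the degrees $1,\dots,n$, but it does not say which.

\begin{question}
For $n\geq2$, does $\mathfrak{d}=\aleph_n$ imply $\dl^n\bA\neq0$?
\end{question}

Finally, our proof of Theorem \ref{scales}(2) uses the guessing property of Claim \ref{guess} in addition to Martin's Axiom.

\begin{question}
Does $\mathsf{MA}$ alone imply that $\dl^1\bA\neq0$ or $\dl^2\bA\neq0$?
\end{question}

By Theorem \ref{scales}(1), in any counterexample the continuum would be weakly compact in $L$.

\end{document}
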